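\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\title[Rapid mixing under all smooth perturbations]{Conservative $C^1$ diffeomorphisms\\ all of whose smooth perturbations mix rapidly}
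\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed connected manifold of dimension at least two we construct volume-preserving $C^1$ diffeomorphisms $g$, arbitrarily close to the identity, such that $f\circ g$ has superpolynomial decay of correlations for \emph{every} volume-preserving $C^\infty$ diffeomorphism $f$. We also show that a generic finite-parameter family of conservative $C^1$ diffeomorphisms is weakly mixing at every value of the parameter. The same results hold for symplectic diffeomorphisms. This strengthens the generic ergodicity theorem of Tang and Li.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ and let $m$ be its normalized volume. We write $\cG$ for the group of $C^1$ diffeomorphisms preserving $m$ or, if $M$ is symplectic and $m$ is the Liouville measure, for the group of symplectic $C^1$ diffeomorphisms. How fast a map $F\in\cG$ forgets its initial condition is measured by the \emph{correlations}
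\[
\cC_n(\vf,\psi;F)=\left|\int\vf\,(\psi\circ F^n)\,dm-\int\vf\,dm\int\psi\,dm\right|.
\]
We call $F$ \emph{rapidly mixing} if for all $0<\alpha\le1$ and $A>0$ there is $C>0$ such that
\begin{equation}\label{eq.rate}
\cC_n(\vf,\psi;F)\le Cn^{-A}\|\vf\|_\alpha\|\psi\|_\alpha\quad\text{for all }n\ge1,
\end{equation}
where $\|\cdot\|_\alpha$ is the H\"older norm with exponent $\alpha$.

Whether a typical conservative system is even ergodic depends on its regularity. For homeomorphisms the answer is positive, by Oxtoby and Ulam \cite{OU}. In high smoothness KAM theory makes it negative \cite{MM,Yo}. In the $C^1$ topology, Bonatti and Crovisier \cite{BC} proved that transitivity is generic, and Avila, Crovisier and Wilkinson \cite{ACW} proved that a generic volume-preserving map with positive entropy is ergodic. Very recently Tang and Li \cite{TL} answered a question of Katok by showing that ergodicity is generic among all volume-preserving $C^1$ diffeomorphisms.

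A generic property may still break down at some moment when the system is deformed, and for families of maps the typical behavior can differ sharply from that of individual maps, as Berger \cite{Be} has shown. The known way of keeping ergodicity along deformations is stable ergodicity. This forces a dominated splitting \cite{AM}, and a generic converse has been announced in \cite{RH}. Hence it is not available near the identity, near an elliptic point, or anywhere on the two-sphere. This leaves two problems. Does the parametric form of Katok's question have a positive answer, that is, is a generic family ergodic at \emph{all} parameters? And can a map without any domination remain ergodic, with a definite rate of mixing, under all smooth perturbations?

We answer both questions affirmatively, for $C^1$ diffeomorphisms. The smooth perturbations need not even be small.

\subsection{Thin families}

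Our results concern sets of maps which are not too large for the uniform distance.

\begin{definition}
Let $\gamma>0$. A set $\cF\subset\cG$ is \emph{$\gamma$-thin} if
\begin{itemize}
\item[i)] there is $L\ge1$ such that $f$ and $f^{-1}$ are $L$-Lipschitz for all $f\in\cF$;
\item[ii)] for every small $\delta>0$, some subset of $\cF$ with at most $\exp(\delta^{-\gamma})$ elements is $\delta$-dense in $\cF$ for the uniform distance.
\end{itemize}
\end{definition}

A set satisfying i) and bounded in $C^r$ is $\gamma$-thin when $r>d/\gamma$, by the entropy estimate of Kolmogorov and Tikhomirov \cite{KT}. A \emph{$k$-parameter family} is a $C^1$ map $(t,x)\mapsto f_t(x)$ from $[0,1]^k\times M$ to $M$ with $f_t\in\cG$ for all $t$. Its members form a $\gamma$-thin set for every $\gamma>0$. With the $C^1$ topology, the $k$-parameter families form a Baire space.

\subsection{Main results}

Our first theorem gives a random diffeomorphism which works for all the elements of a thin set at once.

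\begin{maintheorem}\label{th.A}
Every neighborhood of the identity in $\cG$ contains the support of a Borel probability measure $\PP$ with the following property. Given $0<\alpha\le1$ and $A>0$, there is $\gamma>0$ such that, if $\cF$ is $\gamma$-thin, then for $\PP$-almost every $g$ inequality \eqref{eq.rate} holds for all $F=f\circ g$ with $f\in\cF$, with a constant $C$ independent of $f$.
\end{maintheorem}

What matters here is the order of the quantifiers: $g$ is chosen first, and $f$ may depend on it. In the next two statements $\PP$ is the measure of Theorem~\ref{th.A}.

\begin{maintheorem}\label{th.B}
For $\PP$-almost every $g$, the map $f\circ g$ is rapidly mixing for every $C^\infty$ diffeomorphism $f\in\cG$.
\end{maintheorem}

For families we find that the failure of ergodicity has infinite codimension.

\begin{maintheorem}\label{th.C}
Let $k\ge1$.
\begin{enumerate}
\item Given a $k$-parameter family $(f_t)$, for $\PP$-almost every $g$ all the maps $f_t\circ g$ are rapidly mixing, with constants independent of $t$.
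\item For a residual set of $k$-parameter families, $f_t$ is weakly mixing, and in particular ergodic, for every $t\in[0,1]^k$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The choice $f=g^{-1}$ shows that $f$ cannot range over the whole of $\cG$. Our maps $g$ have a derivative with modulus of continuity $C\exp(-c|\log t|^{1/3})$. We claim nothing about stable ergodicity within the class of $C^r$ maps, $r>1$.
\end{remark}

As in Young's theory \cite{Y}, the rate of mixing comes from estimates on recurrence times and a comparison with a Markov model. Several ingredients already appear in \cite{TL}: independent perturbations in balls of many radii; the fact that an orbit without close returns does not notice whether the perturbation is renewed at each step; and estimates for such returns and for nearby orbits which meet again. Close returns were earlier controlled through random perturbations by Kaloshin and Hunt \cite{KH}. The use of pairs of orbits goes back to the study of stochastic flows \cite{DKK}; see also \cite{DFO} for finite-time mixing of periodically repeated random maps.

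A thin set has doubly exponentially many essentially different elements at scale $2^{-J}$. We therefore need every estimate to fail only with doubly exponentially small probability, and we prove all of them from scratch. The main new step is Proposition~\ref{pr.barrier}, which excludes almost invariant sets by a counting argument in the spirit of those of Peierls in statistical mechanics.

\subsection{Application}

Consider the standard maps of the torus $\TT^2$,
\[
S_k(x,y)=\Big(x+y+\frac k{2\pi}\sin2\pi x,\ y+\frac k{2\pi}\sin2\pi x\Big),\qquad k\in\RR .
\]
For small $|k|$ they have invariant circles filling most of the area. A single perturbation removes all such obstructions for all $k$, although it cannot remove the elliptic points.

\begin{maintheorem}\label{th.D}
There are area-preserving $C^1$ diffeomorphisms $g$ of $\TT^2$, arbitrarily close to the identity, such that
\begin{enumerate}
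\item $S_k\circ g$ is rapidly mixing for every $k\in\RR$;
\item for $1\le k\le3$, the map $S_k\circ g$ has an elliptic fixed point and is not exponentially mixing.
\end{enumerate}
\end{maintheorem}

In Section~\ref{se.standard} we also see that, on every manifold, ``rapidly'' cannot be replaced by ``exponentially'' in Theorem~\ref{th.B}.

\section{Perturbations at all scales}

We denote by $C,c$ positive constants, which may change from line to line. They depend only on $M$, on the construction below and on the Lipschitz bound $L$. Norms without a subscript are those of $L^2$, and $L^2_0$ is the space of complex $L^2$ functions with zero mean.

\subsection{The random diffeomorphism}

Take a finite atlas in which $m$ is a constant multiple of Lebesgue measure, made of Darboux charts in the symplectic case. Fix a large integer $j_0$ and put, for $j\ge j_0$,
\[
\rho_j=2^{-j},\qquad\eta_j=\exp(-j^{1/3}),\qquad\sigma_j=\eta_j\rho_j .
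\]
For each $j$ choose a maximal $\rho_j$-separated set. A \emph{site of level $j$} is a pair $b=(j,z)$ with $z$ in this set. We attach to it a chart around $z$ and the balls
\[
B_b=B(z,2\rho_j)\quad\text{and}\quad B_b^*=B(z,R\rho_j),
\]
where $R\ge10$ is a constant depending on the atlas.

There are smooth divergence-free vector fields $X_{b,v}$, linear in $v\in\RR^d$, supported in $B(z,(R-1)\rho_j)$ and equal to $v$ on $B(z,5\rho_j)$, whose derivatives of order $i$ are $O(\rho_j^{-i}|v|)$. Indeed, with coordinates $y$ centered at $z$ and a cutoff $\chi$ at scale $\rho_j$, take the components $(d-1)^{-1}\sum_l\partial_l\big(\chi\,(v_iy_l-v_ly_i)\big)$. In the symplectic case, multiply by $\chi$ the linear Hamiltonian of the constant field $v$.

Let $k_{b,v}$ be the time $\sigma_j$ map of $X_{b,v}$. The \emph{variable} of the site $b$ is a pair $\omega_b=(v,v')$ of independent uniform points in the unit ball of $\RR^d$. Different sites have independent variables. Put $g_b=k_{b,v}\circ k_{b,v'}$. On $B(z,4\rho_j)$ this is the translation by $\sigma_j(v+v')$. The density of $v+v'$ is Lipschitz, and bounded below on the unit ball.

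Split the sites of level $j$ into a number of classes independent of $j$, so that the centers in each class are $100R\rho_j$ apart. These classes are called \emph{layers}. List all the layers by increasing level, let $G_\ell$ be the product of the maps $g_b$ in the $\ell$-th layer, and define
\[
g=\lim_{\ell\to\infty}G_1\circ G_2\circ\cdots\circ G_\ell .
\]
A layer of level $j$ moves points by $O(\sigma_j)$. Its derivative is $O(\eta_j)$-close to the identity and has Lipschitz constant $O(\eta_j/\rho_j)$. Hence the compositions converge uniformly, and their derivatives have the common modulus of continuity $C\sum_j\eta_j\min\{1,t/\rho_j\}+Ct$. So the limit exists in $\cG$, and it is as close to the identity as we wish when $j_0$ is large. We let $\PP$ be the law of $\omega=(\omega_b)_b$, and also that of $g$.

Fix $f\in\cG$ with $f$ and $f^{-1}$ $L$-Lipschitz, and write
\[
F=f\circ g,\qquad Uu=u\circ F,\qquad x_t=F^t(x).
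\]
For large $j_0$ the following properties hold for all values of the variables.

\begin{enumerate}
\item[(G$_1$)] \emph{Every composition of consecutive layers, finite or not, preserves $m$ and is $2$-bi-Lipschitz. If it involves only levels $\ge j$, it moves points by at most $\rho_j$.}
\item[(G$_2$)] \emph{$F(x)$ depends only on the variables of the sites $b$ with $x\in B_b^*$.}
\item[(G$_3$)] \emph{For each site $b$ we have $F=F_b\circ\hat g_b$, where $F_b$ does not depend on $\omega_b$ and $\hat g_b$ is the identity outside $B_b^*$. Both maps preserve $m$.}
\end{enumerate}

Here $F_b$ is obtained by replacing $g_b$ with the identity, and $\hat g_b=h^{-1}g_bh$, where $h$ is the composition of the layers applied before that of $b$. This formula gives one more property, for a constant $c_0>0$.

\begin{enumerate}
\item[(G$_4$)] \emph{Let $b$ have level $j$ and fix all the variables but $\omega_b$. For $x\in B_b$, the point $\hat g_b(x)$ has a density which is at most $C\sigma_j^{-d}$, is at least $c\sigma_j^{-d}$ on $B(x,c_0\sigma_j)$, and is $C\sigma_j^{-d-1}$-Lipschitz. For every $y$, the law of $\hat g_b^{-1}(y)$ restricted to $B_b$ has density at most $C\sigma_j^{-d}$.}
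\end{enumerate}

\subsection{Oscillation of functions}

For small $\rho>0$ define
\[
V_\rho(u)=\rho^{-d}\iint_{\dist(x,y)<\rho}|u(x)-u(y)|^2\,dm(x)\,dm(y),
\]
and let $W_\rho(u)$ be the same expression without the square. We write $\Var_B(u)$ for the integral over $B$ of $|u-u_B|^2$, where $u_B$ is the mean of $u$ on $B$.

\begin{lemma}\label{le.osc}
Let $s\ge1$, with $s\rho$ small.
\begin{enumerate}
\item $V_{s\rho}(u)\le Cs^CV_\rho(u)$ and
\[
\Var_{B(z,3s\rho)}(u)\le Cs^C\rho^{-d}\int_{B(z,4s\rho)}\int_{B(x,\rho)}|u(x)-u(y)|^2\,dm(y)\,dm(x).
\]
\item If a measure $\nu$ on $\{\dist(x,y)\le s\rho\}$ has both marginals bounded by $m$, then $\int|u(x)-u(y)|^2d\nu\le Cs^CV_\rho(u)$.
\item $W_\rho(u)\ge c\rho\,\|u-\int u\,dm\|_{L^1}$.
\item If $\rho^d\le m(E)\le1/2$, then $V_\rho(\one_E)\ge c\rho\,m(E)^{1-1/d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), place $O(s)$ consecutive balls of radius $\rho/10$ along a minimizing geodesic from $x$ to $y$, choose a uniform point in each, and apply the Cauchy--Schwarz inequality to the telescopic sum. After integration, each pair of points at distance less than $\rho$ has weight at most $Cs^C$. For (2), compare $u(x)$ and $u(y)$ with the value at a uniform point of $B(x,s\rho)$ and use (1).

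Let $u_\rho$ be the local average of $u$ against a normalized bump function of radius $\rho$. Then $\|u-u_\rho\|_{L^1}+\rho\|\nabla u_\rho\|_{L^1}\le CW_\rho(u)$, and (3) follows from the Poincar\'e inequality. For (4), take $u=\one_E$, so that $V_\rho(u)=W_\rho(u)$. We may assume that this is less than a small multiple of $m(E)$. Then $u_\rho\ge2/3$ on a set of measure at least $m(E)/2$, and $u_\rho\le1/3$ on a set of measure at least $1/4$. The Sobolev inequality gives $\|\nabla u_\rho\|_{L^1}\ge c\,m(E)^{1-1/d}$.
\end{proof}

In the next lemma the layers act either on $M$ or diagonally on $M\times M$. Put $Q_\ell u=\EE(u\circ G_\ell)$.

\begin{lemma}\label{le.layers}
If $Q$ is the product, in any order, of the operators $Q_\ell$ of $N$ layers, then the sum over these layers satisfies
\[
\sum_\ell\EE\|u\circ G_\ell-u\|^2\le12N^2\big(\|u\|^2-\|Qu\|^2\big).
\]
\end{lemma}

\begin{proof}
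Since $k_{b,-v}=k_{b,v}^{-1}$, each $Q_\ell$ is the square of a self-adjoint contraction. Thus $0\le Q_\ell\le1$, and for every $w$
\[
\|w-Q_\ell w\|^2\le\langle w,w-Q_\ell w\rangle=\tfrac12\EE\|w\circ G_\ell-w\|^2\le\|w\|^2-\|Q_\ell w\|^2 .
\]
Let $\delta=\|u\|^2-\|Qu\|^2$ and apply the factors of $Q$ to $u$ one at a time. The losses of squared norm add up to $\delta$. So the function $w$ to which $Q_\ell$ is applied satisfies $\|w-u\|^2\le N\delta$ and $\EE\|w\circ G_\ell-w\|^2\le2\delta$. Hence $\EE\|u\circ G_\ell-u\|^2\le12N\delta$.
\end{proof}

\subsection{Resampled dynamics}

Let $\cI$ be the set of all sites in a finite range of levels, and fix the variables outside $\cI$. The \emph{resampled chain} is the Markov chain, on $M$ or on $M\times M$, obtained by applying $F$ with new independent values of the variables in $\cI$ at each step. It preserves $m$, or $m\times m$. A finite path is \emph{fresh} if no ball $B_b^*$ with $b\in\cI$ is visited at two different times.

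\begin{lemma}\label{le.fresh}
For a given initial state, the law of the orbit under $F$ and the law of the resampled chain coincide on the set of fresh paths. If some variables in $\cI$ are given fixed values in $F$, the laws coincide on the fresh paths which avoid the corresponding balls $B_b^*$.
\end{lemma}

\begin{proof}
Reveal the variables as the orbit needs them, according to (G$_2$). Along the paths under consideration, those needed at each step have not been revealed before and have their original law.
\end{proof}

From now on $J$ is a large integer and
\[
\theta=\exp(J^{1/3}).
\]
Observe that $J\le\theta$, and that $\eta_j^{-1}\le\theta^2$ for $j\le4J$. Let $\EE_J$ denote the average over the variables of level $J$, and let $P_J=\EE_JU$ be the transition operator of the chain in which only this level is resampled. Let $\Pi$ be the conditional expectation with respect to a fixed partition of $M$ into \emph{cells of level $J$}, of diameter at most $\rho_J$ and measure at least $c\rho_J^d$.

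\begin{lemma}\label{le.diss}
For all $\omega$ and all $u\in L^2$,
\[
\|Uu-P_Ju\|^2+\|u-\Pi u\|^2\le\theta^C\big(\|u\|^2-\|P_Ju\|^2\big).
\]
\end{lemma}

\begin{proof}
Write $F=p\circ G\circ h$, where $G$ is the composition of the layers of level $J$, and put $w=u\circ p$. Then $P_Ju=(Qw)\circ h$, where $Q$ is the product of the operators of these layers. Let $\delta=\|u\|^2-\|P_Ju\|^2=\|w\|^2-\|Qw\|^2$. Every point lies in some $B_b$ of level $J$, where the layer of $b$ is a random translation. So Lemma~\ref{le.layers} gives $V_{c\sigma_J}(w)\le C\delta$, and Lemma~\ref{le.osc}(1) gives $V_{\rho_J}(w)\le\theta^C\delta$.

By Lemma~\ref{le.osc}(2), $\|w\circ G-w\|^2\le\theta^C\delta$ for all values of the variables of level $J$. This bounds the first term. As $p$ is bi-Lipschitz and preserves $m$, we also have $V_{\rho_J}(u)\le\theta^C\delta$, which bounds the second one.
\end{proof}

The next lemma has no counterpart for $U$, and it is what allows us to treat all the elements of a thin set together. We display the dependence on $f$ by a superscript.

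\begin{lemma}\label{le.stable}
The operator $P_J$ has a bounded kernel. If $f$ and $f'$ are $\delta$-close in the uniform distance, then $\|P_J^f-P_J^{f'}\|\le C\delta\sigma_J^{-d-1}$.
\end{lemma}

\begin{proof}
By (G$_3$) and (G$_4$), the kernel $\mathsf p(x,y)$ of $P_J^f$ is bounded, and $C\sigma_J^{-d-1}$-Lipschitz in $y$. The kernel of $P_J^{f'}$ is $\mathsf p(x,f(f')^{-1}y)$.
\end{proof}

Given $0<\ve\le1/600$, put
\[
K=K_J=\lceil2^{\ve J}\rceil\quad\text{and}\quad n_J=\lfloor2^{J/10}\rfloor .
\]
The following theorem contains the estimates that we need on the resampled chain. Its proof is given in Appendix~\ref{ap}.

\begin{theorem}\label{th.chain}
For all $J$ large, depending only on $L$ and $\ve$, both statements below hold with probability at least $1-e^{-K/3}$.
\begin{enumerate}
\item The norm of $P_J^n$ on $L^2_0$ is at most $2K^{50}\exp(-n/(2K^{50}))$ for all $n\ge1$.
\item If the chain with transition operator $P_J$ starts with law $m$, its first $n_J$ steps form a fresh path with probability at least $1-2^{-J}$.
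\end{enumerate}
\end{theorem}

\section{Removing the noise}

\subsection{Rates of mixing}

Here we deduce Theorem~\ref{th.A} from Theorem~\ref{th.chain}. Given $\alpha$ and $A$, take
\[
\ve=\min\Big\{\frac1{600},\frac{\alpha}{510\,dA}\Big\},\qquad\gamma=\frac{\ve}{20d},\qquad\beta=\frac\alpha{10d},
\]
and let $\cF$ be $\gamma$-thin. Throughout, $\vf$ and $\psi$ are real functions with $\|\vf\|_\alpha,\|\psi\|_\alpha\le1$.

\subsubsection*{Step 1}
Fix $f\in\cF$. We show that, with probability at least $1-2e^{-K/3}$, the conclusions of Theorem~\ref{th.chain} hold and
\begin{equation}\label{eq.compare}
\big|\langle\vf,U^n\psi\rangle-\langle\vf,P_J^n\psi\rangle\big|\le C2^{-\beta J}\quad\text{for all $n\le n_J$ and all $\vf,\psi$.}
\end{equation}

Let $E,E'$ be cells of level $\lfloor J/(10d)\rfloor$ and put $X=\langle\one_E,U^n\one_{E'}\rangle$. A change of one variable $\omega_b$ of level $J$ affects only the orbits which visit $B_b^*$. So it changes $X$ by at most $Cn\rho_J^d$. There are $O(\rho_J^{-d})$ such variables, and the bounded differences inequality \cite{McD} gives
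\[
\PP\big\{|X-\EE_JX|>2^{-J/2}\big\}\le2\exp\Big(-\frac{c\,2^{-J}}{n^2\rho_J^d}\Big)\le2\exp(-c\,2^{4J/5}).
\]
By Lemma~\ref{le.fresh} and Theorem~\ref{th.chain}(2), $\EE_JX$ differs from $\langle\one_E,P_J^n\one_{E'}\rangle$ by at most $2^{-J}$. There are $O(2^{J/5})$ pairs of cells, and $\vf,\psi$ are uniformly $C2^{-\beta J}$-close to functions which are constant on cells. A union bound over $E,E',n$ now gives \eqref{eq.compare}.

\subsubsection*{Step 2}
Choose a $2^{-10dJ}$-dense subset $\cF_J\subset\cF$ with at most $\exp(2^{\ve J/2})$ elements. By the Borel--Cantelli lemma, almost surely, for all large $J$, the conclusions of Step~1 hold at the levels $J$ and $J+1$ for every element of $\cF_J$. Fix such an $\omega$.

Given any $f\in\cF$, take $f'\in\cF_J$ closest to it. Lemma~\ref{le.stable} gives
\[
\big\|(P_i^f)^n-(P_i^{f'})^n\big\|\le Cn2^{-10dJ}\sigma_{J+1}^{-d-1}\le2^{-J}\quad\text{for $i=J,J+1$ and $n\le n_J$.}
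\]
Apply \eqref{eq.compare} to $f'$ at both levels and eliminate the term with $U^n$. We obtain, for every $f\in\cF$, all large $J$ and $n\le n_J$,
\begin{align}
\big|\langle\vf,(P_J^f)^n\psi\rangle-\langle\vf,(P_{J+1}^f)^n\psi\rangle\big|&\le C2^{-\beta J},\label{eq.ladder}\\
\Big|\langle\vf,(P_J^f)^n\psi\rangle-\int\vf\,dm\int\psi\,dm\Big|&\le2K^{50}e^{-n/(2K^{50})}+2^{-J}.\label{eq.decay}
\end{align}
How large $J$ must be does not depend on $f$.

\subsubsection*{Step 3}
Resampling the level $J$ changes $f\circ g$ by $O(\rho_J)$ in the uniform distance. Hence, for fixed $n$, the functions $(P_J^f)^n\psi$ converge uniformly to $\psi\circ(f\circ g)^n$ as $J\to\infty$. Summing \eqref{eq.ladder} over the levels from $J$ on and using \eqref{eq.decay}, we get
\[
\cC_n(\vf,\psi;f\circ g)\le C2^{-\beta J}+2K_J^{50}e^{-n/(2K_J^{50})}\quad\text{for }n\le n_J .
\]
Given a large $n$, let $J$ be the largest integer with $K_J^{51}\le n$. Then $n\le C2^{51\ve J}\le n_J$, and the right hand side is at most $Cn^{-\beta/(51\ve)}\le Cn^{-A}$. This proves Theorem~\ref{th.A}.

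\subsection{Smooth maps and families}

It is enough to consider countably many pairs $(\alpha,A)$. For each of them take $\gamma$ as in Theorem~\ref{th.A} and $r>d/\gamma$. The $C^\infty$ elements of $\cG$ are covered by countably many sets which are bounded in $C^r$ and uniformly bi-Lipschitz, hence $\gamma$-thin. This gives Theorem~\ref{th.B}. The first part of Theorem~\ref{th.C} follows in the same way.

For the second part, observe that $(f_t\circ g)$ is a $k$-parameter family, and that it converges to $(f_t)$ as $g$ tends to the identity. So the families whose members are all rapidly mixing are dense. Let $\Phi$ range over a countable dense set of continuous functions on $M\times M$ with zero mean, and let $i\ge1$. Consider the families such that for each $t$ there is $n$ with
\[
\Big\|\frac1n\sum_{l<n}\Phi\circ(f_t\times f_t)^l\Big\|<\frac1i .
\]
They form an open set, because $[0,1]^k$ is compact. By the mean ergodic theorem, the intersection of these sets consists of the families for which every $f_t\times f_t$ is ergodic, that is, every $f_t$ is weakly mixing. It is therefore a dense $G_\delta$.

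\section{The standard family}\label{se.standard}

The first part of Theorem~\ref{th.D} is a case of Theorem~\ref{th.B}. For the second one, note that $(1/2,0)$ is a fixed point of $S_k$ where the derivative has trace $2-k$. If $g$ is close enough to the identity, then $S_k\circ g$ has a nearby fixed point with trace in $(-2,2)$ for every $k\in[1,3]$. It remains to apply the following lemma.

\begin{lemma}
Assume that $F\in\cG$ has a fixed point where all the eigenvalues have modulus one. Then there are no $C,c,\alpha>0$ such that $\cC_n(\vf,\psi;F)\le Ce^{-cn}\|\vf\|_\alpha\|\psi\|_\alpha$ for all $\vf,\psi$ and $n$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose coordinates centered at the fixed point and a norm for which $|F(x)|\le e^\delta|x|$ near $0$. Let $\vf$ be a bump function supported in $\{|x|\le e^{-2\delta n}\}$. Let $\psi$ be a bump function equal to $1$ on $\{|x|\le e^{-\delta n}\}$ and supported in the ball of twice this radius. For large $n$,
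\[
\cC_n(\vf,\psi;F)\ge\tfrac12\int\vf\,dm\ge c_\delta e^{-2d\delta n},\qquad\|\vf\|_\alpha\|\psi\|_\alpha\le C_\delta e^{3\delta n}.
\]
Since $\delta$ is arbitrary, the conclusion follows.
\end{proof}

On any manifold, given $g\in\cG$ close to the identity, there is a smooth $f\in\cG$ having the same $1$-jet as $g^{-1}$ at some point. By the lemma, $f\circ g$ is not exponentially mixing.

\appendix

\section{Estimates for the resampled chain}\label{ap}

In this appendix we prove Theorem~\ref{th.chain}. The map $f$ is fixed and $J$ is large. We use the numbers
\[
\tau_i=\big\lceil\exp(J^{1/3+i/100})\big\rceil\quad(i=1,2,3),\qquad T=\tau_1,\qquad\Lambda=\exp(J^{3/4}).
\]
Each of $\theta,\tau_1,\tau_2,\tau_3,\Lambda,K$ eventually exceeds any fixed power of the preceding one. Moreover, $(\log\tau_3)^2=o(\log\Lambda)$.

\subsection{Close returns}

Given a finite set $Z\subset M$, we call a site $b$ \emph{frozen} if $B_b^*$ meets $Z$. We denote by $\EE_Z$ the expectation in which the frozen variables have arbitrary fixed values and the others keep their law. All bounds on $\EE_Z$ are uniform in the fixed values.

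\begin{lemma}\label{le.moments}
Let $Y(\omega)$ be the measure of the set of points of $M$, or of $M\times M$, whose orbit up to time $\tau_3$ belongs to a given Borel set of paths. If $\EE_ZY\le a$ whenever $\#Z\le2K(\tau_3+1)$, then $\PP\{Y>ea\}\le e^{-K}$.
\end{lemma}

\begin{proof}
Write $Y^K$ as an integral over $K$ independent initial conditions. Reveal, one step at a time, the variables needed to determine the orbits of the first $K-1$ of them, and let $Z$ be the set of points visited. By (G$_2$), the variables of the sites not frozen by $Z$ remain independent, with their original law. So the last integral has conditional expectation at most $a$. By induction $\EE Y^K\le a^K$, and Markov's inequality concludes the proof.
\end{proof}

Let $\sep_n(x)=\min\{\dist(x_s,x_t):0\le s<t\le n\}$.

\begin{lemma}\label{le.returns}
For all $Z$ and $\rho\ge\rho_{2J}$ we have $\EE_Z\,m\{\sep_{\tau_3}\le\rho\}\le(1+\#Z)\Lambda\rho^d$.
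\end{lemma}

\begin{proof}
Put $a_0=0$, and let $a_n$ be the supremum of $\rho^{-d}\,\EE_Z\,m\{\dist(x_l,x_0)\le\rho\}$ over $1\le l\le n$ and $\rho\ge\rho_{2J}$. We claim that
\begin{equation}\label{eq.rec}
a_n\le\theta^Ca',\qquad\text{where}\quad a'=1+\#Z+na_{\lfloor n/2\rfloor}.
\end{equation}
This gives $a_n\le(1+\#Z)(2n\theta^C)^{1+\log_2n}$, and the lemma follows from the invariance of $m$.

To prove \eqref{eq.rec}, we estimate the measure of $\{\dist(x_n,x_0)\le\rho\}$. Let $s=\lfloor n/2\rfloor$, and let $\iota(x)$ be the distance from $x_s$ to the set $Z\cup\{x_t:0\le t<n,\ t\ne s\}$. All these times $t$ are within $\lfloor n/2\rfloor$ of $s$, so
\begin{equation}\label{eq.iota}
\EE_Z\,m\{\iota\le r\}\le Ca'r^d\quad\text{for }r\ge\rho_{2J}.
\end{equation}
In particular, the points with $\iota\le3R\rho_{2J}$ contribute at most $Ca'\rho^d$.

For any other point, let $j\le2J$ be the smallest level with $\iota>3R\rho_j$, and take a site $b$ of level $j$ with $x_s\in B_b$. This site is not frozen, and $B_b^*$ contains no other $x_t$ with $t<n$. Therefore
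\[
x_0=F_b^{-s}(x_s)\quad\text{and}\quad x_n=F_b^{n-s}(\hat g_b(x_s)).
\]
Say that a point is \emph{near $b$} if it is within $7R\rho_j$ of the center of $b$. If $j>j_0$, then $\iota\le6R\rho_j$, so a point of $Z$ or some $x_t$ with $t\neq s$, $t<n$, is near $b$. We distinguish two cases.

\subsubsection*{Case 1} Either $j=j_0$, or the point near $b$ belongs to $Z$ or has $t<s$. Then $x_s$ lies in the set $A_b$ of those $y\in B_b$ such that the points $F_b^{-t}(y)$, $1\le t\le s$, avoid $B_b^*$ and, if $j>j_0$, one of them or a point of $Z$ is near $b$. This set does not depend on $\omega_b$. For $y\in A_b$, the inequality $\dist(x_n,x_0)\le\rho$ requires $\hat g_b(y)$ to fall in a set of measure at most $C\rho^d$ which does not depend on $\omega_b$. By (G$_4$), this has probability at most $C\sigma_j^{-d}\rho^d$.

\subsubsection*{Case 2} The point near $b$ has $t>s$. Then $\hat g_b(x_s)$ lies in the set $A_b'$ of those $y\in B_b^*$ such that the points $F_b^t(y)$, $1\le t<n-s$, avoid $B_b^*$ and one of them is near $b$. Again this set does not depend on $\omega_b$. For $y\in A_b'$, the point $\hat g_b^{-1}(y)$ must fall in a subset of $B_b$ of measure at most $C\rho^d$ which does not depend on $\omega_b$. This has probability at most $C\sigma_j^{-d}\rho^d$.

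\smallskip
For $j>j_0$, the sets $A_b$ and $\hat g_b^{-1}(A_b')$ are contained in $B_b^*\cap F^s\{\iota\le8R\rho_j\}$, and the balls $B_b^*$ of level $j$ have bounded overlap. By \eqref{eq.iota}, the expectation of $\sum_b(m(A_b)+m(A_b'))$ is at most $Ca'\rho_j^d$. For $j=j_0$ the same bound is trivial. Thus level $j$ contributes at most $C\eta_j^{-d}a'\rho^d$. Summing over $j\le2J$ we obtain \eqref{eq.rec}.
\end{proof}

\subsection{Pairs of orbits}

Let $e(x)$ be the minimum of $\sep_T(x)$ and the distance from $\{x_0,\dots,x_T\}$ to $Z$. Put $D=2R+2L+3$.

\begin{lemma}\label{le.confined}
For $j_0\le j\le J$,
\[
\EE_Z\,(m\times m)\big\{e(x)>D\rho_j\text{ and }\dist(x_t,y_t)\le\rho_j\text{ for all }t\le T\big\}\le\rho_J^{2d}.
\]
\end{lemma}

\begin{proof}
The pairs which come within distance $\rho_{3J}$ at some time $t\le T$ have measure at most $CT\rho_{3J}^d\le\rho_J^{2d}/2$. The remaining ones stay in $\cA=\{\rho_{3J}\le\dist(x,y)\le\rho_j\}$. Their paths are fresh for the levels from $j$ to $4J$, and they avoid the frozen sites of these levels. Fix all the other levels. By Lemma~\ref{le.fresh}, the expected measure of these pairs is at most $\|\one_{\cA}P\one_{\cA}\|^T$, where $P$ is the transition operator of the resampled chain on $M\times M$. It suffices to show that this norm is at most $1-\theta^{-C}$.

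As in Lemma~\ref{le.diss}, we have $Pu=(Q(u\circ p))\circ h$, where $Q$ is a product of $O(J)$ operators $Q_\ell$ and $h$ is $2$-bi-Lipschitz. Pass to the adjoint and apply Lemma~\ref{le.layers} to $Q^*$. We are left to prove that
\begin{equation}\label{eq.hardy}
\|u\|^2\le\theta^C\sum_\ell\EE\|u\circ G_\ell-u\|^2
\end{equation}
for $u$ supported in $\{\rho_{3J}/2\le\dist(x,y)\le2\rho_j\}$, the sum being over the layers of levels from $j$ to $4J$.

Fix $x$ and put $w=u(x,\cdot)$. Call a site $b=(i,z)$ with $j\le i\le4J$ \emph{adapted} if $2R\rho_i\le\dist(x,z)\le20R\rho_i$, and write $B_b'=B(z,3\rho_i)$. There are $O(J)$ adapted sites. The layer of an adapted site fixes $x$ and is a random translation on $B(z,4\rho_i)$. By Lemma~\ref{le.osc}(1), the sum in \eqref{eq.hardy} is at least $\theta^{-C}$ times the integral over $x$ of
\[
\Sigma=\sum_{b\text{ adapted}}\Var_{B_b'}(w).
\]
A point $y$ in the support of $w$ lies in $B_b$ for an adapted site whose level $i$ is given by $4R\rho_i\le\dist(x,y)<8R\rho_i$. Follow the geodesic from $x$ through $y$ outwards, choosing sites by the same rule. We obtain a chain of $O(J)$ distinct adapted sites with nonincreasing levels. Consecutive balls $B'$ in the chain overlap in a set of comparable measure, and $w$ vanishes on the last one. Comparing the means along the chain, we find $\int_{B_b'}|w|^2dm\le CJ\,\Sigma$. Hence $\|w\|^2\le CJ^2\Sigma$, which gives \eqref{eq.hardy}.
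\end{proof}

\begin{lemma}\label{le.pairs}
Let $Y=(m\times m)\{\dist(x_0,y_0)\le\rho_J,\ \dist(x_T,y_T)\le\rho_J\}$. Then
\[
\EE_ZY\le(1+\#Z)\Lambda^2\rho_J^{2d}.
\]
\end{lemma}

\begin{proof}
Put $a=CT(1+\#Z)\Lambda$. By Lemma~\ref{le.returns}, $\EE_Z\,m\{e\le r\}\le ar^d$ for $r\ge\rho_{2J}$. By symmetry we may count only the pairs with $e(x)\le e(y)$. Those with $e(x)\le D\rho_{J-1}$ contribute at most $Ca\rho_J^{2d}$.

For the others, let $j<J$ be the smallest level with $e(x)>D\rho_j$. Then $x$ belongs to the set $H_j=\{e\le2D\rho_j\}$ if $j>j_0$, and we put $H_{j_0}=M$. In both cases $\EE_Z\,m(H_j)\le Ca\rho_j^d$. Lemma~\ref{le.confined} takes care of the pairs which stay within distance $\rho_j$. So let $t$ be the first time with $\dist(x_t,y_t)>\rho_j$. We have $0<t<T$ and $\dist(x_t,y_t)\le2L\rho_j$.

Since $e(x),e(y)>D\rho_j$, the point $y_t$ is at distance more than $\rho_j$ from $Z$ and from all the other points of the two orbits. Let $i$ be the smallest level with $2R\rho_i<\rho_j$, and take a site $b$ of level $i$ with $y_t\in B_b$. It is not frozen, and $B_b^*$ contains no other point of the two orbits.

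Fix $j,t,b$. Let $A_b$ be the set of $x\in H_j$ such that $x_0,\dots,x_T$ avoid $B_b^*$ and $x_t$ is within $(2L+1)\rho_j$ of the center of $b$. Neither this set nor the orbits of its points depend on $\omega_b$. For $x\in A_b$ we need
\[
y_t\in B_b\cap F_b^t\big(\overline B(x_0,\rho_J)\big)\quad\text{and}\quad\hat g_b(y_t)\in F_b^{-(T-t)}\big(\overline B(x_T,\rho_J)\big).
\]
By (G$_4$), the average over $\omega_b$ of the measure of such points $y$ is at most $C\sigma_i^{-d}\rho_J^{2d}$. Moreover, $\sum_bm(A_b)\le Cm(H_j)$. Summing over $b$, $t$ and $j$ gives the bound $\theta^CTa\rho_J^{2d}$, which is enough.
\end{proof}

The square of the Hilbert--Schmidt norm of $\Pi U^T\Pi$ is the sum of
\[
\frac{m(E\cap F^{-T}E')^2}{m(E)\,m(E')}
\]
over all pairs of cells of level $J$. It is therefore at most $C\rho_J^{-2d}Y$.

\begin{definition}
We call $\omega$ \emph{regular} if $\|\Pi U^T\Pi\|_{\mathrm{HS}}^2\le K^2$ and $m\{\sep_{\tau_3}\le\rho\}\le K^2\rho^d$ for all $\rho\ge\rho_{2J}$.
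\end{definition}

It is enough to check the second condition, with a smaller constant, for $O(J)$ dyadic values of $\rho$. Lemmas~\ref{le.moments}, \ref{le.returns} and~\ref{le.pairs} then give
\begin{equation}\label{eq.regular}
\PP\{\omega\text{ is not regular}\}\le CJe^{-K}.
\end{equation}

Let $\cS(\omega)$ be the span of the right singular vectors of $\Pi U^T\Pi$ with singular value at least $1/2$. If $\omega$ is regular, then $\dim\cS(\omega)\le4K^2$. For any $u$, the function $u_1=\Pi u$ satisfies
\[
\tfrac34\dist(u_1,\cS(\omega))^2\le\|u_1\|^2-\|\Pi U^Tu_1\|^2=\|(1-\Pi)U^Tu_1\|^2 .
\]
Consequently,
\begin{equation}\label{eq.slow}
\dist(u,\cS(\omega))\le C\big(\|(1-\Pi)u\|+\|(1-\Pi)U^Tu\|\big).
\end{equation}

\subsection{Barriers}

An almost invariant set has to match the perturbation at every site on its boundary. By \eqref{eq.slow} there are few candidates for such a set. We now show that they are too few for all these matches to occur.

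\begin{definition}
Let $j_0\le j\le2J$. A \emph{barrier of level $j$} is a measurable function $\psi$ with $|\psi|\le1$ such that, for $V=V_{\rho_j}(\psi)$ and some $\lambda$ with $|\lambda|=1$,
\[
V\ge K^5\rho_j^d\quad\text{and}\quad\|U\psi-\lambda\psi\|^2+\|\psi-\Pi\psi\|^2\le V/K .
\]
\end{definition}

\begin{proposition}\label{pr.barrier}
With probability at least $1-e^{-K/2}$, $\omega$ is regular and has no barrier.
\end{proposition}

\begin{proof}
Suppose that $\omega$ is regular and $\psi$ is a barrier of level $j$. Write $\rho=\rho_j$ and $\sigma=\sigma_j$. For each site $b$ of level $j$ define
\[
D_b=\sigma^{-d}\int_{B_b}\int_{B(x,c_0\sigma)}\big|\psi(x)-\psi(\hat g_b^{-1}(y))\big|^2\,dm(y)\,dm(x)\le C\rho^d .
\]
Two points within $c_0\sigma/2$ of each other lie in a common $B_b$. Comparing both with the same $y$, we get $\sum_bD_b\ge cV_{c_0\sigma/2}(\psi)\ge\theta^{-C}V$. So there is a layer on which the sum $\Delta$ of the $D_b$ is at least $\theta^{-C}V$. There are $O(J)$ layers of levels up to $2J$, and we estimate the probability for each fixed layer.

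Put $n=\tau_2$ and $q=1/\tau_3$. Note that $q\Delta\ge K^{9/2}\rho^d$. Let $S$ be a random subset of the layer, containing each site independently with probability $q$. Let $\omega'$ be obtained from $\omega$ by resampling the variables in $S$, and let $F'$ be the corresponding map. Let $F_0$ be obtained by replacing $g_b$ with the identity for all $b\in S$. Then
\[
F=F_0\circ\hat G\quad\text{and}\quad F'=F_0\circ\hat G',
\]
where $\hat G$ is the product of the maps $\hat g_b$, $b\in S$, and $\hat G'$ is defined likewise. With $S^*=\bigcup_{b\in S}B_b^*$, put
\[
\Omega^\pm=\{x\in S^*:F_0^{\pm t}(x)\notin S^*\text{ for }1\le t\le n\}.
\]
A pair $(x,y)$ is \emph{clean} if $x\in\Omega^-$ and $y\in\Omega^+$.

\subsubsection*{Step 1} Keep $\omega$ and $\psi$ fixed. With probability at least $1/2$ over $S$ and $\omega'$:
\begin{itemize}
\item[i)] the clean pairs contribute at least $q\Delta/4$ to $\sum_{b\in S}D_b$;
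\item[ii)] $\|\psi\circ F'-\lambda\psi\|^2\le CqV$.
\end{itemize}

Indeed, $\sum_{b\in S}D_b$ has mean $q\Delta$ and variance at most $C\rho^dq\Delta$. So it exceeds $q\Delta/2$ with probability close to one. A pair $(x,y)$ in the integral $D_b$, with $b\in S$, fails to be clean only if $F^{-t}(x)$ or $F^t(\hat g_b^{-1}(y))$ lies in $S^*$ for some $1\le t\le n$. By regularity, the pairs for which one of these points lies in $B_b^*$ itself contribute at most $CK^2\rho^d$ to $\Delta$. Any other pair fails with conditional probability at most $2nq$, given that $b\in S$. So the expected contribution of the pairs which are not clean is at most $CqK^2\rho^d+2nq^2\Delta=o(q\Delta)$. This gives i) with probability close to one.

Next, $F'=F\circ H$, where $H=\hat G^{-1}\hat G'$ is a product of measure-preserving maps supported in the balls $B_b^*$, $b\in S$. Lemma~\ref{le.osc}(2) bounds the expectation of $\|\psi\circ H-\psi\|^2$ by $CqV$. Since $1/K\le q$, Markov's inequality gives ii) with probability at least $3/4$.

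\subsubsection*{Step 2} Assume i) and ii), and that $\omega'$ is regular. Take a $\rho_{2J}^d$-dense subset of the unit ball of $\cS(\omega')$ and project the values of its elements onto the unit disk. Take also a $\rho_{2J}^d/n$-dense subset of the unit circle. We get at most $\exp(CJK^2)$ \emph{candidates} $(\tilde\psi,\tilde\lambda)$, which depend only on $\omega'$. By ii) and \eqref{eq.slow}, one of them satisfies
\[
\|\psi-\tilde\psi\|^2\le CT^2qV\quad\text{and}\quad n|\lambda-\tilde\lambda|\le\rho_{2J}^d .
\]
To each candidate we associate the functions
\[
a^\pm=\frac1n\sum_{t=1}^n\tilde\lambda^{\mp t}\,\tilde\psi\circ F_0^{\pm t}\quad\text{on }\Omega^\pm .
\]
For $1\le t\le n$ we have $F_0^{-t}=F^{-t}$ on $\Omega^-$ and $F_0^t=F^t\circ\hat G^{-1}$ on $\Omega^+$. For each choice of the sign, the sets $F_0^{\pm t}(\Omega^\pm)$ are pairwise disjoint. Hence the candidate chosen above satisfies
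\begin{multline}\label{eq.decode}
\int_{\Omega^-}|a^--\psi|^2dm+\int_{\Omega^+}|a^+-\psi\circ\hat G^{-1}|^2dm\\
\le C\Big(\frac{T^2qV}n+\frac{n^2V}K+\rho_{2J}^{2d}\Big)=o(q\Delta).
\end{multline}

For each candidate and each $b\in S$ consider
\[
X_b=\int_{B_b\cap\Omega^-}\one_{\Omega^+}(\hat g_b(x))\,\big|a^-(x)-a^+(\hat g_b(x))\big|^2\,dm(x).
\]
Given $S$ and $\omega'$, this is a function of $\omega_b$ alone, with values in $[0,C\rho^d]$. Let $X=\sum_{b\in S}X_b$, and let $\mu$ be its mean over the variables in $S$. For the chosen candidate and the actual values of these variables, \eqref{eq.decode} gives $X=o(q\Delta)$. On the other hand, by (G$_4$),
\[
\mu\ge c\sigma^{-d}\sum_{b\in S}\int_{B_b}\int_{B(x,c_0\sigma)}\one_{\Omega^-}(x)\one_{\Omega^+}(y)\,|a^-(x)-a^+(y)|^2\,dm(y)\,dm(x),
\]
and this is at least $cq\Delta$, by i) and \eqref{eq.decode}. Thus the following event occurs:
\begin{equation}\label{eq.event}
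\text{$\omega'$ is regular, and some candidate has $\mu\ge K^4\rho^d$ and $X\le\mu/2$.}
\end{equation}

\subsubsection*{Step 3} Now let $\omega$ be random too. Given $S$ and $\omega'$, the variables $\omega_b$, $b\in S$, are independent and have their original law. By the Chernoff bound, a candidate with $\mu\ge K^4\rho^d$ has $X\le\mu/2$ with probability at most $\exp(-cK^4)$. So \eqref{eq.event} has probability at most $\exp(CJK^2-cK^4)\le e^{-K}$.

By Steps 1 and 2, if $\omega$ is regular and has a barrier associated with our layer, then with conditional probability at least $1/2$ either $\omega'$ is not regular or \eqref{eq.event} occurs. As $\omega'$ has law $\PP$, \eqref{eq.regular} shows that such $\omega$ lie in a set of probability at most $CJe^{-K}$. We conclude by summing over the layers.
\end{proof}

\subsection{Convergence of the chain}

Here we prove Theorem~\ref{th.chain}(1) for every $\omega$ without barriers. We claim that
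\begin{equation}\label{eq.resolvent}
\|P_Ju-\lambda u\|\ge K^{-50}\|u\|\quad\text{for $u\in L_0^2$ and $|\lambda|=1$.}
\end{equation}
Since $P_J$ is a compact contraction, \eqref{eq.resolvent} implies that its spectrum on $L^2_0$ lies inside the circle $|z|=1-K^{-50}/2$, and that the resolvent has norm at most $2K^{50}$ on this circle. Cauchy's formula then gives the required bound.

Suppose that \eqref{eq.resolvent} fails for some $u$ with $\|u\|=1$, and put $\delta=K^{-49}$. By Lemma~\ref{le.diss},
\[
\|Uu-\lambda u\|^2+\|u-\Pi u\|^2\le\delta .
\]
Let $\nu$ be the sum of the law of $(x,F(x))$ and the law of $(x,y)$, where $x$ has law $m$ and $y$ is uniform in the cell of $x$. We construct a barrier in each of two cases.

\subsubsection*{Case 1} Assume that $\Var_M(|u|)\ge\delta^{1/2}$. We use Cheeger's argument \cite{Ch}. Subtract a median from $|u|$, and let $w$ be whichever of the positive and negative parts has the larger norm. Then $m\{w>0\}\le1/2$ and $\|w\|^2\ge\delta^{1/2}/2$. Also $\int|w(x)-w(y)|^2d\nu\le C\delta$, so that
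\[
\int|w(x)^2-w(y)^2|\,d\nu\le C\delta^{1/2}\|w\|\le C\delta^{1/4}\|w\|^2 .
\]
By the coarea formula, some set $E=\{w^2>t\}$ with measure $v\in(0,1/2]$ satisfies
\[
\|U\one_E-\one_E\|^2+\|\one_E-\Pi\one_E\|^2\le C\delta^{1/4}v\le K^{-12}v .
\]
In particular $E$ fills at least half of some cell, and so $v\ge c\rho_J^d$. Choose $j$ with $\rho_j\le K^{-6}v^{1/d}<2\rho_j$. Then $j_0\le j\le2J$, and Lemma~\ref{le.osc}(4) gives
\[
V_{\rho_j}(\one_E)\ge cK^{-6}v\ge cK^{6d-6}\rho_j^d .
\]
As $d\ge2$, the function $\one_E$ is a barrier.

\subsubsection*{Case 2} Assume that $\Var_M(|u|)<\delta^{1/2}$. Let $w=u/|u|$, with $w=1$ where $u=0$. Then $\|w-u\|^2\le2\delta^{1/2}$. Hence $|\int w\,dm|\le1/2$ and
\[
\|Uw-\lambda w\|^2+\|w-\Pi w\|^2\le C\delta^{1/2}.
\]
Choose $j$ with $\rho_j\le K^{-6}<2\rho_j$, and write $\rho=\rho_j$. By Lemma~\ref{le.osc}(3), $W_\rho(w)\ge c\rho$. Since $|w|=1$, there is $c'>0$ such that the pairs with $\dist(x,y)<\rho$ and $|w(x)-w(y)|\ge c'\rho$ have measure at least $c'\rho^{d+1}$. For such a pair, the average of $|w(x)^l-w(y)^l|^2$ over $1\le l\le\lceil4/(c'\rho)\rceil$ is at least $1$. So there is $l\le CK^6$ for which $\psi=w^l$ satisfies
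\[
V_\rho(\psi)\ge c'\rho\ge cK^{-6}\quad\text{and}\quad V_\rho(\psi)\ge cK^6\rho^d .
\]
Moreover,
\[
\|U\psi-\lambda^l\psi\|^2+\|\psi-\Pi\psi\|^2\le Cl^2\delta^{1/2}\le K^{-12}.
\]
Thus $\psi$ is a barrier. This proves \eqref{eq.resolvent}.

\subsection{Returns of the chain}

It remains to prove Theorem~\ref{th.chain}(2). By \eqref{eq.regular} and Markov's inequality, outside a set of probability $e^{-K/2}$ we have $\EE_J\one_{\{\text{not regular}\}}\le e^{-K/4}$. We assume this, and that $\omega$ is regular. Let $r_t$ be the probability that the chain started with law $m$ lies in the same ball $B_b^*$ of level $J$ at times $0$ and $t$.

For $1\le t\le\tau_2$, Lemma~\ref{le.fresh} gives
\[
r_t\le\EE_J\,m\{\sep_{\tau_3}\le2R\rho_J\}\le CK^2\rho_J^d+e^{-K/4}.
\]

For larger $t$ we show that $P_J^t$ is close to an operator of small rank. Let $u$ be orthogonal to $\cS(\omega)$ and put $\delta=\|u\|^2-\|P_J^{T+1}u\|^2$. Lemma~\ref{le.diss}, applied to $u,P_Ju,\dots,P_J^Tu$, gives
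\[
\|(1-\Pi)u\|+\|U^Tu-P_J^Tu\|+\|(1-\Pi)P_J^Tu\|\le\theta^CT\delta^{1/2}.
\]
By \eqref{eq.slow}, $\|u\|^2\le T^3\delta$. So $P_J^{T+1}$ is the sum of an operator of rank at most $4K^2$ and an operator of norm at most $(1-T^{-3})^{1/2}$. Raise this decomposition to the power $T^4$. For $t\ge\tau_2$ it follows that $P_J^t$ is within $\rho_J^d$, in norm, of an operator of rank at most $4\tau_2K^2$. The latter has trace norm at most $8\tau_2K^2$. The functions $\one_{B_b^*}$ in a layer are orthogonal, with squared norms $O(\rho_J^d)$, and so
\[
r_t\le\sum_b\langle\one_{B_b^*},P_J^t\one_{B_b^*}\rangle\le C\tau_2K^2\rho_J^d .
\]

Hence $r_t\le K^3\rho_J^d$ for all $t\ge1$. By stationarity, the first $n_J$ steps fail to be fresh with probability at most $n_J^2K^3\rho_J^d\le2^{-J}$. Together with Proposition~\ref{pr.barrier}, the exceptional set has probability at most $2e^{-K/2}\le e^{-K/3}$. The proof of Theorem~\ref{th.chain} is complete.

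\begin{thebibliography}{ACW}

\bibitem[AM]{AM} A. Arbieto, C. Matheus, \emph{A pasting lemma and some applications for conservative systems}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. IH\'ES 124 (2016).

\bibitem[Be]{Be} P. Berger, \emph{Generic family with robustly infinitely many sinks}, Invent. Math. 205 (2016).

\bibitem[BC]{BC} C. Bonatti, S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004).

\bibitem[Ch]{Ch} J. Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, in Problems in Analysis, Princeton Univ. Press, 1970.

\bibitem[DFO]{DFO} D. Dolgopyat, B. Fayad, A. Okunev, \emph{Long-time stochasticity for periodic iterations of random surface maps}, arXiv:2610.42083.

\bibitem[DKK]{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).

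\bibitem[KH]{KH} V. Kaloshin, B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem[KT]{KT} A. N. Kolmogorov, V. M. Tikhomirov, \emph{$\ve$-entropy and $\ve$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).

\bibitem[MM]{MM} L. Markus, K. R. Meyer, \emph{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. 144 (1974).

\bibitem[McD]{McD} C. McDiarmid, \emph{On the method of bounded differences}, in Surveys in Combinatorics, Cambridge Univ. Press, 1989.

\bibitem[OU]{OU} J. C. Oxtoby, S. M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941).

\bibitem[RH]{RH} J. Rodriguez Hertz, \emph{A $C^1$-generic dichotomy: zero Lyapunov exponents or stable ergodicity}, arXiv:2612.45457.

\bibitem[TL]{TL} D. Tang, Z. Li, \emph{Generic ergodicity of volume-preserving $C^1$ diffeomorphisms}, arXiv:2612.44215.

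\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Travaux de Herman sur les tores invariants}, Ast\'erisque 206 (1992).

\bibitem[Y]{Y} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999).

\end{thebibliography}

\end{document}
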